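\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}

\title{Symmetric Domination for Partially Absorbing Boundaries\\ with Applications to the Robin Heat Content}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that among bounded Lipschitz sets of given volume in $\R^d$, $d\geq2$, the ball is the unique maximizer of the Robin heat content, at every time and for every positive Robin parameter. Equivalently, the lifetime of partially reflected Brownian motion with a uniform starting point is stochastically largest in the ball. The Bossel--Daners inequality is the large time limit of this result, and the Saint-Venant inequality of Bucur and Giacomini is its integral over time. The proof follows the method of symmetric domination of Drewitz, Sousi and Sun. Their domination relation is not preserved by the Robin heat flow, and we find a quadratic relation that is. Rearranging around $\infty$, we also show that a partially reactive target of given volume absorbs the fewest particles by any given time when it is a ball. Both results allow incompressible stirring. Finally, the ball always maximizes the $L^q\to L^2$ norm of the Robin semigroup if and only if $q\geq2$.

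\medskip
\noindent\emph{Keywords:} heat content, isoperimetric inequality, partially reflected Brownian motion, rearrangement inequality, Robin boundary condition, trapping.
\end{abstract}

\section{Introduction}

\subsection{A Weighted Rearrangement Inequality}

Consider a Brownian motion with generator $\Delta$ in a bounded Lipschitz open set $\Omega\subset\R^d$. It is reflected at $\pa\Omega$, and it is killed at rate $\beta>0$ per unit of boundary local time. The probability $u_t(x)$ that it survives until time $t$ when started at $x$ solves the heat equation with $u_0\equiv1$ and the Robin condition $\pa_nu+\beta u=0$, where $n$ is the outer normal (see~\cite{P90}). One may equally think of $u$ as the temperature of a body that cools by Newton's law. The \emph{heat content} is
\[
Q_\Omega(t):=\int_\Omega u_t(x)\dd x .
\]
Let $B$ be a ball with $|B|=|\Omega|$. For the Dirichlet condition $\beta=\infty$, the Brascamp--Lieb--Luttinger inequality~\cite{BLL74} gives
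\begin{equation}\label{goal}
Q_\Omega(t)\leq Q_B(t)\qquad\text{for all }t>0 .
\end{equation}
The problem we solve is whether \eqref{goal} holds for $0<\beta<\infty$.

Several consequences of \eqref{goal} are known theorems. As $t\to\infty$, it says that the ball minimizes the first Robin eigenvalue. This was proved by Bossel~\cite{B86} in the plane and, twenty years later, by Daners~\cite{D06} in all dimensions. Integrating \eqref{goal} against ${\rm d}t$ gives the Saint-Venant inequality of Bucur and Giacomini~\cite{BG15}. Integrating against $t\dd t$ gives the $L^2$ comparison of torsion functions of Alvino, Nitsch and Trombetti~\cite{ANT23}. To our knowledge, \eqref{goal} itself has remained open, even in the plane.

The classical symmetrization theory for parabolic equations~\cite{Ba76,MR86,ALT90} does not apply, because rearrangement can increase the Robin energy
\[
\mathcal E(f,f):=\int_\Omega|\nabla f|^2+\beta\int_{\pa\Omega}f^2 .
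\]
For example, a function equal to $1$ on one component of $\Omega$ and to $2$ on another has finite energy, while its rearrangement has a jump.

We will derive \eqref{goal} from an inequality that also covers exterior domains. Throughout, $d\geq2$, $\beta\in(0,\infty)$, and $\Omega\subset\R^d$ is an open set, not necessarily connected, with nonempty compact Lipschitz boundary. Thus either $\Omega$ is bounded (the \emph{interior case}) or its complement is (the \emph{exterior case}).

\begin{defin}\label{D:sharp}
In the interior case, for measurable $U\subset\Omega$, let $U^\sharp$ be the centered open ball of volume $|U|$. In the exterior case, if $|\R^d\setminus U|<\infty$, let $U^\sharp$ be the complement of the centered closed ball of volume $|\R^d\setminus U|$. Put $D:=\Omega^\sharp$, and let $R$ be the radius of $\pa D$. For $f:\Omega\to[0,1]$ with $1-f$ integrable, define
\[
f^\sharp(x):=\int_0^1 1_{\{f>\tau\}^\sharp}(x)\dd\tau,\qquad x\in D .
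\]
\end{defin}

In the interior case $f^\sharp$ is the symmetric decreasing rearrangement. In the exterior case it is the rearrangement around $\infty$ used in~\cite{DSS14}.

A \emph{stirring field} is a bounded measurable vector field $b_s(x)$ on $(0,\infty)\times\Omega$ that vanishes for $x$ outside a fixed ball and satisfies $\int_\Omega b_s\cdot\nabla\psi=0$ for all $s$ and all $\psi\in H^1(\Omega)$. So $b_s$ is divergence free and tangent to $\pa\Omega$. Let $u$ and $v$ be the weak solutions of
\begin{align}
\pa_su&=\Delta u-b\cdot\nabla u\ \text{ in }\Omega, & \pa_nu+\beta u&=0\ \text{ on }\pa\Omega, & u_0&=g,\label{equ}\\
\pa_sv&=\Delta v\ \text{ in }D, & \pa_nv+\beta v&=0\ \text{ on }\pa D, & v_0&=\phi.\label{eqv}
\end{align}
A subscript on $u$ or $v$ always denotes time. We work in two settings.
\begin{itemize}
\item[(I)] $\Omega$ is interior or exterior, $b$ is any stirring field, $g\equiv1$ and $\phi\equiv1$.
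\item[(II)] $\Omega$ is bounded, $b=0$, $g:\Omega\to[0,1]$ is measurable, and $\phi$ is \emph{admissible}. This means that $\phi\in C^\infty(\overline D)$ is positive, radial and nonincreasing in $|x|$, that $-\Delta\phi/\phi$ is nondecreasing in $|x|$, and that $\pa_n\phi+\beta\phi\geq0$ on $\pa D$.
\end{itemize}

\begin{teo}\label{T:dom}
In both settings, for all $0<t\leq t'$,
\begin{equation}\label{main}
\int_D\big(v_t^2-(u_t^\sharp)^2\big)\frac{v_{t'}}{v_t}\dd x\ \geq\ \int_D\big(\phi^2-(g^\sharp)^2\big)\frac{v_{t+t'}}{\phi}\dd x .
\end{equation}
In setting {\rm(I)} the right side is zero, and the inequality is strict unless $\Omega$ is a translate of $D$.
\end{teo}

The plan of the proof is taken from Drewitz, Sousi and Sun~\cite{DSS14}. To compare the total masses killed in two trapping problems, they prove a stronger relation between the two survival profiles, called symmetric domination, which can be passed from one time to the next. In our notation it reads $\int\omega\,(v_s-u_s^\sharp)\geq0$ for all radially monotone weights $\omega\geq0$. The desired inequality is the case $\omega\equiv1$.

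A partially absorbing boundary does not preserve this relation (Remark~\ref{R:fail}), so we change it in two ways. We compare the squares of the profiles, and we use only weights generated by the symmetric solution. Say that $v_s$ \emph{dominates} $u_s$ if
\begin{equation}\label{dom}
\int_D\big(v_s^2-(u_s^\sharp)^2\big)\frac{v_{s'}}{v_s}\dd x\geq0\qquad\text{for all }s'\geq s .
\end{equation}
We will show that the integral is nondecreasing in $s$ when $s+s'$ is held fixed. Hence domination persists once it holds. The constant weight is still available, at $s'=s$. Squaring loses nothing, because $\int_\Omega u_t^2=Q_\Omega(2t)$ in the setting of \eqref{goal}.

\begin{rmk}
Three other ideas in the proof come from earlier work. Lemma~\ref{L:level} is a weighted form of the level set estimate of Bossel and Daners~\cite{B86,D06}. Differentiating rearranged quantities along a parabolic flow goes back to~\cite{Ba76,MR86}. Without the rearrangement, the integral of $u_s^2v_{s'}/v_s$ is a relative entropy in the sense of~\cite{MMP05}. What is new is the relation \eqref{dom}, and the fact that the level set estimate tolerates these weights as long as $s\leq s'$.
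\end{rmk}

\subsection{Exit and Trapping Problems}

In setting (I), the total mass killed by time $t$ is
\[
L_t(\Omega,b):=\int_\Omega(1-u_t(x))\dd x .
\]
It is finite also in the exterior case. Our first application is the following.

\begin{teo}\label{T:heat}
In the interior and in the exterior case, for every stirring field $b$ and every $t>0$,
\begin{equation}\label{heat}
L_t(\Omega,b)\geq L_t(\Omega^\sharp,0).
\end{equation}
The inequality is strict unless $\Omega$ is a translate of $\Omega^\sharp$. In particular, \eqref{goal} holds for all $\beta\in(0,\infty)$, and equality at a single time forces $\Omega$ to be a ball.
\end{teo}

For bounded $\Omega$, let $\zeta_\Omega$ be the lifetime of the partially reflected motion with a uniform starting point. Since $\mathbb P(\zeta_\Omega>t)=Q_\Omega(t)/|\Omega|$, we obtain:

\begin{cor}
If $B$ is a ball with $|B|=|\Omega|$, then $\E[F(\zeta_\Omega)]\leq\E[F(\zeta_B)]$ for every nondecreasing $F\geq0$.
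\end{cor}

The results of~\cite{BG15} and~\cite{ANT23} quoted above are the cases $F(z)=z$ and $F(z)=z^2$.

In the exterior case, regard $K:=\R^d\setminus\Omega$ as a target surrounded by a Poisson cloud of Brownian particles of intensity $\varrho$. The particles bounce off $K$ and react with it at rate $\beta$ per unit of local time, as in the model of Collins and Kimball~\cite{CK49}. The probability that no reaction occurs by time $t$ is $e^{-\varrho L_t(\Omega,b)}$. By Theorem~\ref{T:heat}, for given $|K|$ this is largest for a ball in a medium at rest.

\begin{rmk}
For $\beta=\infty$ and $b=0$, the exterior quantity $L_t$ is the expected volume of the Wiener sausage of $K$, minus $|K|$. Inequality \eqref{heat} is then a case of the theorem of Peres and Sousi~\cite{PS12}. The extension in~\cite{DSS14} includes soft traps, but these are potentials through which the particles move freely, so reflection is not covered. For the effect of incompressible drifts with a Dirichlet boundary or with no boundary, see~\cite{INRZ10,HRR25}.
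\end{rmk}

\subsection{Comparison of Operator Norms}

Let $\Omega$ be bounded. Let $A$ be the self-adjoint operator associated with $\mathcal E$ on $H^1(\Omega)$, and let $P_t^\Omega:=e^{-tA}$. Write $\|\cdot\|_{q\to2}$ for the operator norm from $L^q$ to $L^2$. The Bossel--Daners inequality says that the ball maximizes $\|P_t^\Omega\|_{2\to2}$, and \eqref{goal} says that it maximizes $\|P_t^\Omega\|_{\infty\to2}$. Our second application finds all the exponents with this property.

\begin{teo}\label{T:norm}
If $2\leq q\leq\infty$, then for all bounded Lipschitz $\Omega$ and all $\beta,t>0$,
\begin{equation}\label{norm}
\|P_t^\Omega\|_{q\to2}\leq\|P_t^{\Omega^\sharp}\|_{q\to2}.
\end{equation}
If $1\leq q<2$, then \eqref{norm} fails for some $\Omega$, $\beta$ and $t$.
\end{teo}

\begin{rmk}\label{R:fail}
If the linear domination relation were preserved by the Robin heat flow, we would have $\|P_t^\Omega g\|_2\leq\|P_t^{\Omega^\sharp}g^\sharp\|_2$ for all $g:\Omega\to[0,1]$, and so \eqref{norm} for all $q\geq1$. The second part of Theorem~\ref{T:norm} rules this out. Related elliptic counterexamples, also built from two balls, appear in~\cite{ANT23}.
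\end{rmk}

\subsection{Outline}

Section~\ref{S:dom} proves Theorem~\ref{T:dom}. Sections~\ref{S:heat} and~\ref{S:norm} deduce Theorems~\ref{T:heat} and~\ref{T:norm} from it. Section~\ref{S:open} lists questions that we have not resolved. Appendix~\ref{S:app} contains the routine facts on weak solutions and level sets.

\section{Proof of Theorem~\ref{T:dom}}\label{S:dom}

The following notation treats the two cases together.
\begin{itemize}
\item In the interior case, $D_r:=\{|x|<r\}$ for $0\leq r\leq R$, and $e(x):=x/|x|$.
\item In the exterior case, $D_r:=\{|x|>r\}$ for $r\geq R$, and $e(x):=-x/|x|$.
\end{itemize}
So $e$ is the outer normal of $D_r$, and it points towards $\pa D$. We call a radial function on $D$ \emph{monotone} if it is nonincreasing in the direction $e$. Radial functions are also viewed as functions of $r=|x|$. Let $I(r)$ be the area of the sphere of radius $r$.

For $f$ as in Definition~\ref{D:sharp} and $0\leq\tau<1$, put
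\[
m_f(\tau):=|\{x\in\Omega:f(x)\leq\tau\}|<\infty ,
\]
and define $r_f(\tau)$ by $|D\setminus D_{r_f(\tau)}|=m_f(\tau)$. Then $\{f^\sharp>\tau\}=D_{r_f(\tau)}$. Let
\begin{equation}\label{deficit}
\delta_f(\tau):=\Per(\{x\in\Omega:f(x)>\tau\})-I(r_f(\tau)),
\end{equation}
where $\Per$ is the perimeter in $\R^d$. By the isoperimetric inequality, applied to the level set or to its complement, $\delta_f\geq0$. We also use the standard bound $\|f^\sharp-k^\sharp\|_1\leq\|f-k\|_1$.

\medskip
\noindent{\bf Proof of Theorem~\ref{T:dom}.}
Define the radial function $\alpha_s$ by $\nabla v_s=-\alpha_sv_s\,e$. Then
\begin{equation}\label{lambda}
\lambda_s:=-\pa_s\log v_s=-\frac{\Delta v_s}{v_s}=\Div(\alpha_se)-\alpha_s^2 .
\end{equation}
Put $T:=t+t'$, and for $0\leq s\leq t$ let
\[
\omega_s:=\frac{v_{T-s}}{v_s},\qquad\Phi(s):=\int_D\big(1-\omega_s(u_s^\sharp)^2\big)\dd x .
\]
The integral $\int_D(1-v_sv_{T-s})$ does not depend on $s$. This follows from Lemma~\ref{L:dual} in setting (I), and from the symmetry of the semigroup in setting (II). Subtracting this constant from $\Phi$ shows that \eqref{main} is equivalent to $\Phi(t)\geq\Phi(0)$.

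By Lemma~\ref{L:reg} and the $L^1$ bound above, $\Phi$ is locally absolutely continuous on $(0,t]$. It is continuous at $0$ by dominated convergence. In the exterior case the domination is $0\leq1-\omega_s\leq1-v_T$, which holds because $v_s\leq1$ decreases in $s$.

Fix $s\in(0,t)$, and abbreviate $\omega:=\omega_s$, $\alpha:=\alpha_s$ and $\gamma:=\alpha_{T-s}$. Since $s\leq T-s$, Lemma~\ref{L:radial} below gives
\begin{equation}\label{weights}
0\leq\alpha\leq\gamma\leq\beta,\qquad\text{and by definition}\qquad\nabla\omega=-(\gamma-\alpha)\,\omega\,e .
\end{equation}
In particular $\omega$ is monotone. Consider the smooth vector field
\[
N:=\omega\,(\alpha+\gamma)\,e=-\omega\,\nabla\log(v_sv_{T-s}).
\]
By \eqref{weights}, $\Div N=\omega\Div((\alpha+\gamma)e)-\omega(\gamma^2-\alpha^2)$. Together with \eqref{lambda} this gives
\begin{equation}\label{omegadot}
\pa_s\omega_s=\omega\,(\lambda_s+\lambda_{T-s})=\Div N-2\omega\alpha^2 .
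\end{equation}

Now let $s$ be one of the almost all times at which $\Phi$ is differentiable and Lemma~\ref{L:reg}(b) applies. Write
\begin{equation}\label{fh}
f:=u_s,\qquad h:=-\pa_su_s,\qquad\Theta(\tau):=\omega(r_f(\tau)).
\end{equation}
The function $\Theta$ is bounded, positive, nondecreasing and right-continuous on $[0,1)$. We extend it to $[1,\infty)$ by its left limit at $1$. We have
\[
\Phi(s+\eps)-\Phi(s)=\int_D(\omega_s-\omega_{s+\eps})(u_{s+\eps}^\sharp)^2+\int_D\omega\,\big((f^\sharp)^2-(u_{s+\eps}^\sharp)^2\big).
\]
Divide by $\eps$ and let $\eps\downarrow0$. Using \eqref{omegadot} for the first term and Lemma~\ref{L:step} for the second, we get
\[
\Phi'(s)\geq-\int_D(f^\sharp)^2(\Div N-2\omega\alpha^2)+2\int_\Omega hf\,\Theta(f).
\]
Lemma~\ref{L:level} then yields
\begin{equation}\label{Phidot}
\Phi'(s)\geq4\int_0^1\tau\,(\omega\gamma)(r_f(\tau))\,\delta_f(\tau)\dd\tau\geq0 .
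\end{equation}
This proves \eqref{main}.

Suppose that equality holds in setting (I). Then the integrand in \eqref{Phidot} vanishes for almost every $(s,\tau)$. Choose such pairs with $s_k\downarrow0$ and $\tau_k\in(\frac14,\frac34)$, and let $U_k:=\{u_{s_k}>\tau_k\}$. Then
\[
|\Omega\setminus U_k|\leq4\|1-u_{s_k}\|_1\to0 .
\]
So the radii $r_k$ of $U_k^\sharp$ tend to $R$, and $\alpha_{T-s_k}(r_k)\to\alpha_T(R)=\beta>0$. Hence the deficit \eqref{deficit} of $U_k$ vanishes for large $k$. By the equality case of the isoperimetric inequality, $U_k$ is a translate of $D_{r_k}$ up to a null set. Letting $k\to\infty$, we see that $\Omega$ is a translate of $D$ up to a null set. Since $\Omega$ is Lipschitz, the null set is empty.
\qed

\medskip
It remains to prove the three lemmas. The first concerns only the symmetric problem.

\begin{lem}\label{L:radial}
For $0<s\leq s'$ we have $0\leq\alpha_s\leq\alpha_{s'}\leq\beta$. Moreover, $\alpha_s$ and $\lambda_s$ are nondecreasing in the direction $e$.
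\end{lem}

\begin{proof}
We first show that $v_\eps/\phi$ is monotone for every $\eps>0$. Let $\lambda_0:=-\Delta\phi/\phi$, and let $\beta_0\geq0$ be the value of $\beta+\pa_n\phi/\phi$ on $\pa D$. The function $z:=v/\phi$ solves
\[
\pa_sz=\Delta z+2\nabla\log\phi\cdot\nabla z-\lambda_0z,\qquad\pa_nz+\beta_0z=0,\qquad z_0\equiv1 .
\]
Let $Z$ be the diffusion with generator $\Delta+2\nabla\log\phi\cdot\nabla$, reflected at $\pa D$, and let $\ell$ be its boundary local time. By the Feynman--Kac formula,
\[
z_\eps(x)=\E_x\exp\Big\{-\int_0^\eps\lambda_0(Z_s)\dd s-\beta_0\ell_\eps\Big\}.
\]
The radius $|Z|$ is a one-dimensional diffusion. Run two copies of it independently until they meet, and together afterwards. Before they meet, the copy that started farther from $\pa D$ stays farther from it. That copy collects no local time, and its values of $\lambda_0$ are at most those of the other copy. Hence $z_\eps$ is monotone. So is $v_\eps=\phi z_\eps$, which means that $\alpha_\eps\geq0$.

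Next, let $P_s$ be the Robin semigroup of $D$, and let $F,G$ be bounded positive radial functions with $F/G$ monotone. We claim that $P_sF/P_sG$ is monotone, by the switching argument of Karlin and McGregor~\cite{KM59}. Let $\xi,\eta$ be the radii of two independent partially reflected motions started from $r_1,r_2$, where $r_1$ is farther from $R$. Set $F=G=0$ after killing. Then
\[
P_sF(r_1)P_sG(r_2)-P_sG(r_1)P_sF(r_2)=\E\big[F(\xi_s)G(\eta_s)-G(\xi_s)F(\eta_s)\big].
\]
Exchanging $\xi$ and $\eta$ after their first meeting preserves their joint law and reverses the sign of the integrand. So the event that they meet by time $s$ contributes zero. If they do not meet and both survive, their order is kept and the integrand is nonnegative. This proves the claim.

Taking $F=v_\eps$ and $G=\phi$, we find that $v_{s+\eps}/v_s$ is monotone. This says that $\alpha_{s+\eps}\geq\alpha_s$. Since $\pa_s\alpha_s=e\cdot\nabla\lambda_s$, the statement about $\lambda_s$ follows. By \eqref{lambda}, with primes denoting derivatives in $r$, we have in both cases
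\[
0\leq e\cdot\nabla\lambda_s=\alpha_s''+\frac{d-1}{r}\alpha_s'-\frac{d-1}{r^2}\alpha_s-2\alpha_s\,e\cdot\nabla\alpha_s .
\]
The right side would be negative at a positive interior local maximum of $\alpha_s$, so there is no such maximum. Also $\alpha_s\to0$ at the end of the range of $r$ opposite to $R$, that is, at $0$ or at $\infty$. Therefore $\alpha_s$ is nondecreasing in the direction $e$, and $\alpha_s\leq\alpha_s(R)=\beta$.
\end{proof}

In the next two lemmas we keep the notation \eqref{weights}--\eqref{fh}.

\begin{lem}\label{L:step}
We have
\[
\liminf_{\eps\downarrow0}\frac1\eps\int_D\omega\,\big((f^\sharp)^2-(u_{s+\eps}^\sharp)^2\big)\geq2\int_\Omega hf\,\Theta(f).
\]
\end{lem}

\begin{proof}
Define $\Psi$ by $\Psi(|D\setminus D_r|):=\int_{D\setminus D_r}\omega$. Its derivative at $|D\setminus D_r|$ is $\omega(r)$. Since $\omega$ is monotone, $\Psi$ is convex, and $\Psi'(m_f(\tau))=\Theta(\tau)$. For $k:\Omega\to[0,1]$ with $1-k$ integrable, the layer cake formula gives
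\[
\int_D\omega\,\big(1-(k^\sharp)^2\big)=\int_0^12\tau\,\Psi(m_k(\tau))\dd\tau .
\]
Let $\Gamma(z):=\int_0^z2\tau\Theta(\tau)\dd\tau$ on $[0,1]$, and extend it by constants to a Lipschitz function on $\R$. By convexity of $\Psi$,
\[
\int_D\omega\,\big((f^\sharp)^2-(k^\sharp)^2\big)\geq\int_0^12\tau\,\Theta(\tau)\big(m_k(\tau)-m_f(\tau)\big)\dd\tau=\int_\Omega\big(\Gamma(f)-\Gamma(k)\big).
\]
Take $k=u_{s+\eps}$, which equals $f-\eps h+o(\eps)$ in $L^1$. The right side is then
\[
\int_\Omega\big(\Gamma(f)-\Gamma(f-\eps h)\big)+o(\eps).
\]
We have $\Gamma'(\tau)=2\tau\Theta(\tau)$ for all but countably many $\tau\in[0,1]$. On the exceptional level sets of $f$, $h=0$ almost everywhere by Lemma~\ref{L:reg}(b). The lemma now follows by dominated convergence.
\end{proof}

\begin{lem}\label{L:level}
We have
\[
2\int_\Omega hf\,\Theta(f)\geq\int_D(f^\sharp)^2(\Div N-2\omega\alpha^2)+4\int_0^1\tau\,(\omega\gamma)(r_f(\tau))\,\delta_f(\tau)\dd\tau .
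\]
\end{lem}

\begin{proof}
Write $m:=m_f$. Let $\sigma_i(\tau)$ be the perimeter of $\{f>\tau\}$ relative to $\Omega$. Let $\sigma_e(\tau)$ be the area of the part of $\pa\Omega$ on which the trace of $f$ exceeds $\tau$. Let $J(\tau)$ be the density of the image of the measure $|\nabla f|^2\dd x$ under $f$. By Lemma~\ref{L:coarea}, for almost every $\tau\in(0,1)$,
\begin{equation}\label{geom}
\sigma_i+\sigma_e=I+\delta_f,\qquad\sigma_i^2\leq Jm' .
\end{equation}
Here and in all integrals over $\tau$, the functions $I,\omega,\alpha,\gamma$ are evaluated at $r_f(\tau)$.

The function $\Theta_\eps(\tau):=\eps^{-1}\int_\tau^{\tau+\eps}\Theta$ is Lipschitz and nondecreasing. As $\eps\downarrow0$, we have $\Theta_\eps\downarrow\Theta$ everywhere and $\Theta_\eps'\to\Theta'$ almost everywhere, where $\Theta'$ is the pointwise derivative. Formula \eqref{test} with $G(\tau)=\tau\Theta_\eps(\tau)$ reads
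\[
\int_\Omega hf\,\Theta_\eps(f)=\int_0^1(\Theta_\eps+\tau\Theta_\eps')J\dd\tau+\beta\int_{\pa\Omega}f^2\Theta_\eps(f).
\]
By monotonicity, $f^2\Theta_\eps(f)\geq\int_0^f2\tau\Theta(\tau)\dd\tau$. Dominated convergence on the left and Fatou's lemma on the right give
\begin{equation}\label{fatou}
\int_\Omega hf\,\Theta(f)\geq\int_0^1\big(\omega J+\tau\Theta'J+2\beta\tau\omega\sigma_e\big)\dd\tau .
\end{equation}

Consider a level $\tau$ with $r_f(\tau)>0$ at which $m$ is differentiable and \eqref{geom} holds. The chain rule and \eqref{weights} give $\Theta'=(\gamma-\alpha)\,\omega\,m'/I$. From $\sigma_i^2\leq Jm'$ we get
\[
J\geq2\alpha\tau\sigma_i-\alpha^2\tau^2m',\qquad\frac{Jm'}{I}\geq\frac{\sigma_i^2}{I}\geq2\sigma_i-I .
\]
We now use both $\gamma\geq\alpha$ and $\beta\geq\gamma$. They show that the integrand in \eqref{fatou} is at least
\begin{align*}
&\tau\omega\big[2\alpha\sigma_i+(\gamma-\alpha)(2\sigma_i-I)+2\gamma\sigma_e\big]-\omega\alpha^2\tau^2m'\\
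&\qquad=\tau\omega\big[2\gamma(\sigma_i+\sigma_e)-(\gamma-\alpha)I\big]-\omega\alpha^2\tau^2m'\\
&\qquad=\tau\omega(\alpha+\gamma)I+2\tau\omega\gamma\,\delta_f-\omega\alpha^2\tau^2m' .
\end{align*}
If $r_f(\tau)=0$, then $I=\delta_f=0$, so the last line is again a lower bound.

We integrate the first and third terms of that line. The flux of $N$ out of $D_r$ is $\omega(\alpha+\gamma)I$. In the exterior case, $N$ and $\Div N$ decay rapidly by Lemma~\ref{L:reg}(c). The divergence theorem and Fubini's theorem therefore give
\[
\int_0^1\tau\omega(\alpha+\gamma)I\dd\tau=\int_0^1\tau\int_{\{f^\sharp>\tau\}}\Div N\dd x\dd\tau=\frac12\int_D(f^\sharp)^2\Div N .
\]
On $(0,1)$, the measure ${\rm d}m$ is the image of Lebesgue measure under $f^\sharp$, and $m'\dd\tau$ is at most its nonatomic part. If $f^\sharp(x)\in(0,1)$ is not an atom of ${\rm d}m$, then $|x|=r_f(f^\sharp(x))$. Hence
\[
\int_0^1\omega\alpha^2\tau^2m'\dd\tau\leq\int_D\omega\alpha^2(f^\sharp)^2 .
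\]
Substituting these into \eqref{fatou} and multiplying by $2$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{T:heat}}\label{S:heat}

We prove \eqref{heat} at time $2t$. Theorem~\ref{T:dom} in setting (I), with $t'=t$, gives
\begin{equation}\label{squares}
\int_\Omega(1-u_t^2)=\int_D\big(1-(u_t^\sharp)^2\big)\geq\int_D(1-v_t^2),
\end{equation}
with strict inequality unless $\Omega$ is a translate of $D$.

Let $\tilde u$ solve \eqref{equ} with $\tilde u_0\equiv1$ and the stirring field $\tilde b_s:=-b_{2t-s}1_{\{s<2t\}}$. Then \eqref{squares} holds for $\tilde u$ as well. Applying Lemma~\ref{L:dual} first in $\Omega$ and then in $D$, we obtain
\[
L_{2t}(\Omega,b)=\int_\Omega(1-u_t\tilde u_t)\geq\frac12\int_\Omega(1-u_t^2)+\frac12\int_\Omega(1-\tilde u_t^2)\geq\int_D(1-v_t^2)=L_{2t}(D,0).
\]
The second inequality is strict unless $\Omega$ is a translate of $D$. For bounded $\Omega$ we have $Q_\Omega(t)=|\Omega|-L_t(\Omega,0)$, so \eqref{goal} and its equality case follow.
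\qed

\section{Proof of Theorem~\ref{T:norm}}\label{S:norm}

Theorem~\ref{T:dom} in setting (II), with $t'=t$, says that
\begin{equation}\label{schur}
\|P_t^\Omega g\|_2^2\leq\int_D(g^\sharp)^2\,\frac{P_{2t}^D\phi}{\phi}\dd x
\end{equation}
for every admissible $\phi$ and every $g:\Omega\to[0,1]$. By positivity of the semigroup, truncation and scaling, such $g$ suffice to compute $\|P_t^\Omega\|_{q\to2}$.

For $q=\infty$, take $\phi\equiv1$. The right side of \eqref{schur} is at most $\|g\|_\infty^2\|P_t^D1\|_2^2$. For $q=2$, take $\phi$ to be the first Robin eigenfunction of $D$, which is admissible. The right side then equals $\|g\|_2^2\|P_t^D\|_{2\to2}^2$.

Let $2<q<\infty$, and put $\theta:=1/(q-1)\in(0,1)$. Define
\[
\phi_0:=1,\qquad\phi_{k+1}:=(P_{2t}^D\phi_k)^\theta .
\]
We show by induction that every $\phi_k$ is admissible. Suppose that $\phi_k$ is, and let $\alpha_{2t},\lambda_{2t}$ correspond to the solution of \eqref{eqv} started from $\phi_k$. By Lemma~\ref{L:radial}, the smooth positive function $\phi_{k+1}$ is nonincreasing in $|x|$, and
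\[
-\frac{\Delta\phi_{k+1}}{\phi_{k+1}}=\theta\lambda_{2t}+\theta(1-\theta)\alpha_{2t}^2
\]
is nondecreasing in $|x|$. On $\pa D$ we have $\pa_n\phi_{k+1}+\beta\phi_{k+1}=(1-\theta)\beta\phi_{k+1}\geq0$. So $\phi_{k+1}$ is admissible.

Since $\phi_1\leq\phi_0$, the sequence decreases. With $c:=\min P_{2t}^D1\in(0,1]$, induction gives $\phi_k\geq c^{\theta/(1-\theta)}$. Thus $\phi_k$ converges to a positive function $\psi$ with $P_{2t}^D\psi=\psi^{q-1}$. Apply \eqref{schur} to $\phi_k$, let $k\to\infty$, and use H\"older's inequality:
\[
\|P_t^\Omega g\|_2^2\leq\int_D(g^\sharp)^2\psi^{q-2}\leq\|g\|_q^2\,\|\psi\|_q^{q-2}.
\]
On the other hand, $\|P_t^D\psi\|_2^2=\int_D\psi P_{2t}^D\psi=\|\psi\|_q^q$. Hence $\|\psi\|_q^{q-2}\leq\|P_t^D\|_{q\to2}^2$, which proves \eqref{norm}.

Finally, let $1\leq q<2$. Let $\Omega$ be the union of two balls $B_1,B_2$ of volume $\frac12$ with disjoint closures, and let $g:=1_{B_1}$. The spectral theorem and Jensen's inequality give
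\[
\|P_t^\Omega g\|_2\geq\|g\|_2\exp\big\{-t\,\mathcal E(g,g)/\|g\|_2^2\big\},\qquad\text{so}\qquad\|P_t^\Omega\|_{q\to2}\geq2^{\frac1q-\frac12}e^{-2t\beta\Per(B_1)}.
\]
The Robin heat kernel of $D$ is at most the Neumann heat kernel $p_t$. Since $|D|=1$,
\[
\|P_t^D\|_{q\to2}\leq\|P_t^D\|_{1\to2}\leq\sup_{x\in D}p_{2t}(x,x)^{1/2}.
\]
The right side does not depend on $\beta$, and it tends to $1$ as $t\to\infty$. So \eqref{norm} fails if we take first $t$ large and then $\beta$ small.
\qed

\section{Some Open Questions}\label{S:open}

The example in Section~\ref{S:norm} uses a nonconstant initial temperature. For bounded $\Omega$, $g\equiv1$ and $b=0$, is it true that $\int_Eu_t\leq\int_{E^\sharp}v_t$ for every measurable $E\subset\Omega$? We have proved this only for $E=\Omega$. A positive answer would compare all $L^p$ norms of the Robin torsion functions. That would be a step towards the pointwise comparison of these functions, which is proved in~\cite{ANT23} for $d=2$ and left open there for $d\geq3$.

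For $\beta=\infty$, the results of~\cite{PS12,DSS14} allow the target to move. A moving target that reflects particles also pushes them. In the frame of the target this produces a drift that is not tangent to the boundary, so Theorem~\ref{T:heat} does not apply. Does a partially reactive ball still absorb the least when it stays at rest?

\appendix
\section{Properties of Solutions and Level Sets}\label{S:app}

The facts below are standard. We give the arguments because $\pa\Omega$ is only Lipschitz and $\Omega$ may be unbounded. In the exterior case, a weak solution is understood to satisfy $1-u\in L^2(0,T;H^1)\cap C([0,T];L^2)$ for all $T$.

\begin{lem}\label{L:reg}
In both settings, the following hold for every $T>0$.
\begin{itemize}
\item[\rm(a)] $0\leq u\leq1$. The map $s\mapsto1-u_s\in L^1(\Omega)$ is continuous on $[0,T]$ and locally absolutely continuous on $(0,T]$.
\item[\rm(b)] For almost every $s$ this map is differentiable, and $f:=u_s$, $h:=-\pa_su_s$ have the following properties. We have $\nabla f\in L^1\cap L^2$, and $h=0$ almost everywhere on each level set of $f$. For every bounded $\psi$ with $\nabla\psi\in L^2(\Omega)$,
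\begin{equation}\label{weak}
\int_\Omega h\psi=\int_\Omega\nabla f\cdot\nabla\psi+\int_\Omega\psi\,b_s\cdot\nabla f+\beta\int_{\pa\Omega}f\psi .
\end{equation}
For every Lipschitz $G:[0,1]\to\R$,
\begin{equation}\label{test}
\int_\Omega h\,G(f)=\int_\Omega G'(f)|\nabla f|^2+\beta\int_{\pa\Omega}f\,G(f).
\end{equation}
\item[\rm(c)] $v$ is radial and smooth on $(0,T]\times\overline D$, it lies between two positive constants, and $v_s\to\phi$ pointwise as $s\downarrow0$. In the exterior case, $1-v$ and all its derivatives decay faster than any power of $|x|$ as $|x|\to\infty$, uniformly in $s\leq T$.
\end{itemize}
\end{lem}

\begin{proof}
Let $A$ be the self-adjoint operator associated with $\mathcal E$ on $H^1(\Omega)$, now for either type of $\Omega$. In setting (II), $u_s=e^{-sA}g$ is continuous in $L^2$ on $[0,T]$, and smooth on $(0,T]$ with values in the domain of $A$.

In setting (I), take a ball $B_0$ containing $\pa\Omega$ and the support of $b$, and $\chi\in C_c^\infty(\R^d)$ with $\chi=1$ on $B_0$. For $y:=u-1+\chi$, equation \eqref{equ} becomes
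\[
\pa_sy+Ay=-b\cdot\nabla y-\Delta\chi,\qquad y_0=\chi\in H^1(\Omega).
\]
By Lions' theorem~\cite[Ch.~XVIII]{DL92}, it has a unique weak solution in $L^2(0,T;H^1)$. The right side then lies in $L^2(0,T;L^2)$. Since $A$ is nonnegative and self-adjoint with form domain $H^1$, it follows that $\pa_sy$ and $Ay$ lie in $L^2(0,T;L^2)$.

In both settings, testing with $(u-1)_+$ and with $u_-$ gives $0\leq u\leq1$. In the exterior case, $1-u$ is a bounded solution of the heat equation outside $B_0$ with zero initial data. It is therefore at most the probability that Brownian motion reaches $B_0$ by time $T$, which has Gaussian decay in $|x|$. Extend it by zero to negative times. Interior estimates then give Gaussian decay of all its derivatives, uniformly in $s\leq T$. This upgrades the $L^2$ statements to the $L^1$ statements in (a) and (b). With a cutoff, it also extends the weak formulation to the test functions in \eqref{weak}.

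For $\psi=G(f)$, the drift term in \eqref{weak} vanishes because $G(f)\nabla f$ is a gradient. This gives \eqref{test}. By interior elliptic regularity $f\in H^2_{\rm loc}(\Omega)$, so $\nabla f$ and $\Delta f$ vanish almost everywhere on each level set. Hence so does $h=-\Delta f+b_s\cdot\nabla f$.

Part (c) follows from parabolic regularity on the smooth domain $D$, the Feynman--Kac formula, and the same decay estimate.
\end{proof}

\begin{lem}\label{L:dual}
In setting {\rm(I)}, fix $T>0$. Let $\tilde u$ solve \eqref{equ} on $[0,T]$ with $\tilde u_0\equiv1$ and the field $\tilde b_s=-b_{T-s}$. Then
\[
\int_\Omega(1-u_s\tilde u_{T-s})=L_T(\Omega,b)\qquad\text{for all }0\leq s\leq T.
\]
\end{lem}

\begin{proof}
By Lemma~\ref{L:reg}, the left side is continuous on $[0,T]$ and locally absolutely continuous on $(0,T)$. To differentiate it, apply \eqref{weak} to $u_s$ with test function $\tilde u_{T-s}$, and to $\tilde u_{T-s}$ with test function $u_s$. The symmetric terms cancel. What remains is $\int_\Omega b_s\cdot\nabla(u_s\tilde u_{T-s})=0$. So the left side is constant, and at $s=T$ it equals $L_T(\Omega,b)$.
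\end{proof}

\begin{lem}\label{L:coarea}
For $f$ as in Lemma~\ref{L:reg}{\rm(b)}, the density $J$ exists, and \eqref{geom} holds for almost every $\tau\in(0,1)$.
\end{lem}

\begin{proof}
By the coarea formula~\cite[Ch.~3]{AFP00}, the image of $|\nabla f|\dd x$ under $f$ is $\sigma_i(\tau)\dd\tau$. So the image of $|\nabla f|^2\dd x$ is also absolutely continuous. The Cauchy--Schwarz inequality on $\{\tau<f\leq\tau+\eps\}$ gives
\[
\Big(\int_\tau^{\tau+\eps}\sigma_i\Big)^2\leq\big(m_f(\tau+\eps)-m_f(\tau)\big)\int_\tau^{\tau+\eps}J .
\]
Dividing by $\eps^2$ and letting $\eps\downarrow0$ gives $\sigma_i^2\leq Jm_f'$ almost everywhere.

Let $G$ be Lipschitz and nondecreasing with $G(0)=0$. Since $\pa\Omega$ is Lipschitz, the extension of $G(f)$ by zero has total variation $\int_\Omega|\nabla G(f)|+\int_{\pa\Omega}G(f)$ on $\R^d$; see~\cite[Ch.~3]{AFP00}. By the coarea formula, this says
\[
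\int_0^1G'(\tau)\Per(\{f>\tau\})\dd\tau=\int_0^1G'(\tau)\big(\sigma_i(\tau)+\sigma_e(\tau)\big)\dd\tau .
\]
As $G$ is arbitrary, $\sigma_i+\sigma_e=\Per(\{f>\tau\})=I+\delta_f$ almost everywhere.
\end{proof}

\end{document}
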